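\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\sC}{{\mathcal C}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
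\newcommand{\fgl}{{\mathfrak{gl}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}

\title{Smooth images of spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a projective manifold is spherical as soon as it is the image
of a complete spherical variety under some morphism, equivariant or not.
This answers Lazarsfeld's problem on images of flag varieties in the setting
of all spherical varieties, with no restriction on the Picard number or on
the singularities of the source. The proof combines minimal rational curves
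with a degeneration of the Cox ring.
\end{abstract}

\maketitle

\section{Introduction}

All varieties are complex. A normal variety $Y$ with an action of a
connected reductive group $G$ is \emph{spherical} if a Borel subgroup of $G$
has a dense orbit in $Y$. Flag varieties, toric varieties and wonderful
compactifications of groups and symmetric spaces are the basic examples.

Which projective manifolds are images of such varieties? Answering a
question of Remmert and Van de Ven, Lazarsfeld proved in \cite{La2} that the
only positive-dimensional smooth image of $\bP^n$ is $\bP^n$, and he raised
the problem for flag varieties of Picard number one. Hwang and Mok solved it
with varieties of minimal rational tangents (VMRT): the image is the flag
variety itself or a projective space \cite{HM1,HM2}. Flag varieties of
higher Picard number were studied by Lau \cite{Lau}. Occhetta and
Wi\'sniewski conjectured that smooth images of complete toric varieties are
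toric, and proved this for images of Picard number one \cite{OW}. Recently
Liu determined the normal images of $\bP^n$ \cite{Liu}.

The difficulty is that a surjection $f:Y\to X$ need not be equivariant, so
that no group acts on $X$ to begin with. The usual remedy is \emph{target
rigidity}: if all deformations of $f$ come from automorphisms of $X$, then
the action descends. This holds for Fano manifolds of Picard number one with
non-linear VMRT \cite{HM2}, and Brion and Fu established it for most
wonderful group compactifications \cite{BF}. But it fails for projective
spaces and for many projective bundles, and it is a condition on the unknown
manifold $X$. Our main result makes no assumption on $X$.

\begin{theorem}\label{thm:main}
Let $Y$ be a complete spherical $G$-variety, and $f:Y\to X$ a surjective
morphism onto a projective manifold.
\begin{enumerate}
\item[(i)] $X$ is spherical under a connected reductive group, each of
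whose simple factors has type $A$ or is isogenous to a simple factor of $G$.
\item[(ii)] If $Y$ is toric, then so is $X$.
\item[(iii)] If $Y$ is a flag variety of $G$, then $X$ is a product of
projective spaces and of a flag variety onto which $Y$ maps equivariantly.
\end{enumerate}
\end{theorem}

The substance of the theorem is (i); the other two statements fall out of
its proof. The group cannot be taken to be $G$ in general, since every $Y$
maps onto a projective space.

When $f$ is finite, the Lie algebra of $G$ gives multivalued vector fields
on $X$. Applying $\sO_X$-linear forms on $f_*\sO_Y$ to them, we get genuine
vector fields, and we show that there are enough of these. Suppose first
that no smooth blow-up of $X$ is compatible with the action on $Y$. Then
minimal rational curves show that the multivalued behaviour is confined to
direct factors of $X$ which are projective spaces
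(Proposition \ref{prop:product}). In general we pass to exceptional divisors
until we reach this situation. This defines a degeneration of the Cox ring
of $X$. The main point is that its special fiber is normal
(Proposition \ref{prop:normal}), which lets us lift the vector fields back
to $X$.

Several ingredients are borrowed. The comparison of the branches of a
multivalued vector field along a minimal rational curve is due to Hwang and
Mok, see \cite{HM2,Hw2,Hw3}. Lemma \ref{lem:laz} is Lazarsfeld's positivity
theorem for branched covers \cite{La1}. The degenerations of the source are
those of Popov \cite{P} and Alexeev--Brion \cite{AB}.

Section \ref{sec:aux} contains preliminaries on multivalued vector fields.
Minimal rational curves are used in Section \ref{sec:curves}, and the
degeneration is studied in Section \ref{sec:deg}. The theorem is proved in
Section \ref{sec:proof}, and applied in Section \ref{sec:appl}.

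\section{Some auxiliary results}\label{sec:aux}

We replace $G$ by a finite cover so that all line bundles on normal
$G$-varieties are linearizable, and write $\fg$ for its Lie algebra. We use
\cite{T} as a general reference. Recall that a spherical variety is rational
and Cohen--Macaulay, that its irreducible $G$-stable closed subvarieties are
spherical (in particular normal), and that its algebra of regular functions
is finitely generated and multiplicity-free.

A \emph{spherical cover} of a projective manifold $X$ is a finite morphism
$f:Y\to X$, where $Y$ is a finite disjoint union of spherical $G$-varieties
$Y_j$, each mapping onto $X$. Then $f$ is flat, and $X$ is unirational,
hence simply connected. Put $K:=\C(X)$ and $L_j:=\C(Y_j)$. By \emph{trace}
we always mean the trace divided by the degree.

Every $\xi\in\fg$ defines a derivation $\sO_X\to f_*\sO_Y$. Thus
$\varphi\circ\xi$ is a local vector field on $X$ for every local section
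$\varphi$ of $(f_*\sO_Y)^\vee$. These fields generate a subsheaf
$\sT_1\subset T_X$, and we set $\sT_{i+1}:=\sT_i+[\sT_1,\sT_i]$.

A divisorial valuation $v$ of $K$ is \emph{invariant} if all its extensions
to all $L_j$ are $G$-invariant. A derivation $D:K\to\bar K$ is
\emph{logarithmic} along $v$ if $v(Dh)\geq v(h)$ for all $h\in K$ and all
extensions of $v$ to $\bar K$. The elements of $\fg$ are logarithmic along
invariant valuations. A non-empty connected closed submanifold
$C\subsetneq X$ is \emph{admissible} if the integral closure of the ideal
$I_C\sO_Y$ is $G$-stable.

\begin{lemma}\label{lem:adm}
{\rm (i)} The exceptional divisor of the blow-up of an admissible
submanifold has a spherical cover.

{\rm (ii)} Assume that $X$ has no admissible submanifold. Then $\sT_1$ is
tangent to no non-empty closed subvariety other than $X$, and $\sT_i=T_X$
for $i\gg0$. Moreover, the preimage of any prime divisor of $X$ meets an
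open $G$-orbit.
\end{lemma}

\begin{proof}
(i) The group $G$ acts on the normalized blow-up of $I_C\sO_Y$, which is
finite over the blow-up of $C$. Take the disjoint union of the components
of its exceptional divisor.

(ii) By flatness, each $\xi\in\fg$ is locally a combination of sections of
$\sT_1$ with coefficients in $\sO_Y$. So an ideal preserved by $\sT_1$ has
$G$-stable pull-back. A derivation which preserves an ideal also preserves
the ideals of the components and of the singular locus of its zero set
\cite{Se}. Hence a minimal subvariety to which $\sT_1$ is tangent is
admissible, unless it is $X$. This gives the first assertion. The sheaf
$\bigcup\sT_i$ has full rank, since $G$ has open orbits, and it preserves
the Fitting ideals of $T_X/\bigcup\sT_i$. So it equals $T_X$. Finally, if
the preimage of a prime divisor $\Delta$ is $G$-stable, then so is the
ideal $f^*\sO_X(-\Delta)$, and $\sT_1$ is tangent to $\Delta$.
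\end{proof}

We now turn to multivalued vector fields on a vector space $E$ of dimension
$d+1\geq2$ over an algebraically closed field $k$ of characteristic zero.
Let $k[E]^+_1$ be the space of algebraic functions on $E$ which are integral
over $k[E]$ and homogeneous of degree one.

\begin{lemma}\label{lem:laz}
Let $S$ be a normal graded domain, finite over $k[E]$, and let
$s\in S_1\setminus E^*$. Then there is a $k[E]$-linear map
$\varphi:S\to k[E]$ of degree $-1$ such that $\varphi(s)\neq0$.
\end{lemma}

\begin{proof}
Let $P$ be a resolution of $\Proj S$, with map $p:P\to\bP E$. Write
$p_*\omega_{P/\bP E}=\sO\oplus\sE$. Then $H^i(\sE(-1-i))=0$ for $0<i<d$ by
the Kawamata--Viehweg and Grauert--Riemenschneider theorems, and for $i=d$
because $P$ is connected. So $\sE(-1)$ is $0$-regular, hence globally
generated. The natural map $\sE\to(p_*\sO_P/\sO)^\vee$ is generically an
isomorphism, so some section of $\sE(-1)$ does not kill $s$.
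\end{proof}

A \emph{multifield} on $E$ is a linear map $D:E^*\to k[E]^+_1$. We extend it
to a derivation of $k(E)$. Given a finite family $D_1,\ldots,D_e$ of
multifields which is stable under conjugation over $k(E)$, write
\[
\prod_m(u-D_m(\ell))=u^e+\sum_{i=1}^e p_i(\ell^i)\,u^{e-i}
\qquad(\ell\in E^*).
\]
We call the tensors $p_i\in\End(\Sym^iE^*)=k[E]_i\otimes\Sym^iE$ the
\emph{coefficients} of the family.

Let $\sD$ be any set of multifields. A subspace $W\subset E^*$ is
\emph{autonomous} if $D(\ell)$ is algebraic over $\Sym W$ for all
$\ell\in W$ and $D\in\sD$. We put
\[
N(\sD):=\{\ell\in E^*\mid D(\ell)\in E^*\text{ for all }D\in\sD\}.
\]
Write the differential of $D(\ell)$ as $\sum_m h_m\otimes J_m(\ell)$, where
the algebraic functions $h_m$ are linearly independent over $k$ and
$J_m\in\End(E^*)$. Then the autonomous subspaces are the submodules of $E^*$
over the algebra generated by all the $J_m$, for all $D\in\sD$. In
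particular, some finite subset of $\sD$ has the same autonomous subspaces
and the same space $N$ as $\sD$.

\begin{lemma}\label{lem:aut}
Assume that $N(\sD)=0$.

{\rm (i)} There are only finitely many minimal non-zero autonomous subspaces
$W_1,\ldots,W_s$. Their sum is direct, and each has dimension at least $2$.

{\rm (ii)} Assume also that $\sD$ is a finite family stable under
conjugation, and that $E^*=\bigoplus W_i$. Then the $\GL(E)$-orbit of the
point $p=(p_i)$ is closed. The neutral component of its stabilizer is the
torus $\bG_m^s$ acting by scalars on each $W_i$.
\end{lemma}

\begin{proof}
(i) An autonomous line lies in $N(\sD)$, by homogeneity. It remains to see
that distinct simple submodules $W,W'$ are not isomorphic. Suppose that
$\psi:W\to W'$ is an isomorphism, and let $\ell\in W$. The partial
derivatives of $D(\ell)$ are then partial derivatives of $D(\psi\ell)$. So
they are algebraic over both $\Sym W$ and $\Sym W'$, hence constant. Thus
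$W\subset N(\sD)$, a contradiction.

(ii) The torus $\bG_m^s$ fixes $p$. Let $\lambda=(\lambda_m)$ be a
one-parameter subgroup of its centralizer $\prod\GL(W_m)$ such that
$\lambda(t)p$ has a limit at $0$. Then each $p_i$ preserves $\Sym^iW'$,
where $W'\subset W_m$ is the space of highest $\lambda_m$-weight. So $W'$ is
autonomous and $\lambda_m$ is scalar. By the Hilbert--Mumford criterion, $p$
has closed orbit and finite stabilizer under $\prod\PGL(W_m)$. A point fixed
by a reductive subgroup has closed orbit if and only if its orbit under the
centralizer is closed \cite{Lu}. This proves the first assertion. The second
follows, as the stabilizer of $p$ permutes the $W_m$.
\end{proof}

\begin{lemma}\label{lem:noval}
Assume that $N(\sD)=0$ and that $0$ and $E^*$ are the only autonomous
subspaces. Then there is no divisorial valuation of $k(\bP E)$ along which
all $D\in\sD$ are logarithmic.
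\end{lemma}

\begin{proof}
Suppose there is one. Choose a linear form which is non-zero at the generic
point of its center, and take the Gauss extension to $k(E)$ for which this
form is a unit. We write it as an absolute value, with residue field
$\kappa$. It is bounded by $1$ on $k[E]$, so its center is given by a point
$z\in\kappa\otimes E$.

On the space $k(E)\otimes E$ of derivations, consider the norm
$\|\delta\|:=\sup|\delta h|/|h|$. Its unit ball $\Lambda$ is the lattice of
logarithmic vector fields, and
$\|[\delta,\delta']\|\leq\|\delta\|\,\|\delta'\|$. For $a\in E$ put
$c_a:=\|\partial_a\|$. Let $c:=\max c_a$ and $E_1:=\{a\mid c_a<c\}$, a
proper subspace. Differentiating a polynomial of least degree that vanishes
at $z$, we see that $c>1$. Fix $u\in k(E)$ with $|u|=1/c$. For $\lambda$ in
the dual lattice $\Lambda^\vee$, let $\bar\lambda\in\kappa\otimes E^*$ be
the reduction of $u\lambda$. The common kernel in $E$ of the forms
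$\bar\lambda$ is $E_1$.

Let $D\in\sD$, and let $p_i$ be the coefficients of the family of its
conjugates. These conjugates have norm at most $1$, so
$p_i\in\Sym^i\Lambda$. Since the bracket with $\partial_a$ is coefficientwise
differentiation, we get
\[
|\langle\partial_{a_1}\cdots\partial_{a_m}p_i,(u\lambda)^i\rangle|
\leq c_{a_1}\cdots c_{a_m}\,c^{-i}.
\]
Hence the form $p_i(\bar\lambda^i)\in\kappa[E]_i$ vanishes to order $i$ at
$z$, and its derivatives of order $i$ that involve a vector of $E_1$ are
zero. So this form is killed by $\partial_z$ and by $\partial_a$ for
$a\in E_1$. As $D(\bar\lambda)$ is a root of the polynomial with these
coefficients,
\begin{equation}\label{eqn:pde}
\partial_aD(\bar\lambda)=0\quad(a\in E_1),\qquad
\partial_zD(\bar\lambda)=0.
\end{equation}
The first equation says that $E_1^\perp$ is autonomous. Thus $E_1=0$.

Let $E_2\subset E$ be the smallest subspace with $z\in\kappa\otimes E_2$. We
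treat the second equation by the classical argument for linear systems of
finite type. Consider the quotient of the $\Sym E$-module $\Sym E\otimes E^*$
by the components of all the tensors $z\otimes\bar\lambda$, taken with
respect to a $k$-basis of $\kappa$. As $E_1=0$, its fiber at any
$\mu\in E^*$ with $\mu(z)\neq0$ vanishes. So a power of $E_2$ kills this
module, and \eqref{eqn:pde} shows that $D(\ell)(x+sb)$ is a polynomial in
$s$ for all $\ell\in E^*$ and $b\in E_2$. The integral equation for
$D(\ell)$ shows that this polynomial has degree at most one, and that its
slope $\partial_bD(\ell)$ is a root of $u^e+\sum p_i(\ell^i)(b)\,u^{e-i}$.
So $\partial_bD(\ell)$ is constant. The same holds over $\kappa$ for $b=z$.

If $\ell\in E_2^\perp$, then $|\ell|<1$, hence $|p_i(\ell^i)|<1$, that is,
$p_i(\ell^i)(z)=0$. It follows that $\partial_zD(\ell)=0$. Therefore
$E_2^\perp$ is autonomous, and $E_2=E$. But then every $D(\ell)$ is linear,
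which contradicts $N(\sD)=0$.
\end{proof}

\section{Minimal rational curves and product decompositions}
\label{sec:curves}

In this section, $f:Y\to X$ is a spherical cover such that $X$ \emph{has no
admissible submanifold}. We also fix a principal bundle $X^\sharp\to X$
under a torus $T$, and a lift of the $G$-action to
$Y^\sharp:=Y\times_XX^\sharp$ which commutes with $T$. For
$\varphi\in H^0(X,(f_*\sO_Y)^\vee)$ and $\xi\in\fg$, we get a $T$-invariant
vector field $\varphi\circ\xi$ on $X^\sharp$. Let $\fh$ be the Lie algebra
generated by these fields.

\begin{proposition}\label{prop:product}
{\rm (i)} $X$ is a product of projective spaces and of a manifold $X'$ such
that each map $Y_j\to X'$ is equivariant for some action of $G$ on $X'$.

{\rm (ii)} $X$ has no invariant valuation.

{\rm (iii)} Assume that $Y_1^\sharp$ is spherical. Then a product $G_0$ of
$G$ and of general linear groups acts on $X^\sharp$, commuting with $T$ and
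through vector fields in $\fh$, so that $X^\sharp$ is spherical. If $G$ is a
torus, then a maximal torus of $G_0$ has a dense orbit.
\end{proposition}

Let $Y_j'$ be the normalization of $X$ in the subfield of $L_j$ generated by
$K$ and all $\xi(K)$, $\xi\in\fg$. Let $B\subset X$ be the branch divisor of
$f':Y':=\bigsqcup Y'_j\to X$. In the next three lemmas we assume that
$B\neq\emptyset$.

As in \cite{BF}, a \emph{family of minimal rational curves} is a component
$\sK$ of the normalized space of rational curves on $X$ whose subfamily
$\sK_x$ through a general point $x$ is non-empty and projective. Its VMRT
$\sC_x\subset\bP T_x(X)$ is the closure of the set of tangent directions at
$x$. We need the following known facts.
\begin{enumerate}
\item[(a)] On a general member of $\sK_x$, the tangent bundle splits as
$\sO(2)\oplus\sO(1)^{d-1}\oplus\sO^{\dim X-d}$, where $\dim\sC_x=d-1$. The
fiber at $x$ of the positive part is the affine tangent space of $\sC_x$ at
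the corresponding point \cite[Sec.~1]{Hw1}.
\item[(b)] If a component of $\sC_x$ is a cone, then $\sC_x$ is a union of
linear subspaces \cite[Prop.~13]{HM2}.
\item[(c)] If $\sC_x$ is a union of linear subspaces, then there are a
$\bP^d$-bundle $U$ over a smooth variety and a dominant generically finite
morphism $q:U\to X$ which maps the general fibers birationally onto their
images, and their lines to members of $\sK$ \cite[Thm.~3.1]{A}.
\end{enumerate}

\begin{lemma}\label{lem:linear}
There is a family of minimal rational curves on $X$ whose members meet $B$,
and whose VMRT is a union of linear subspaces.
\end{lemma}

\begin{proof}
We first show that every $u:\bP^1\to X$ with image not contained in $B$ is
free. The sheaf $f'_*\sO_{Y'}$ is a direct summand of $f_*\sO_Y$, hence
locally free. So the curve $Y'\times_X\bP^1$ is reduced, and the pull-back
of $\sO(-1)$ to it has no section. Thus $u^*(f'_*\sO_{Y'})^\vee$ is globally
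generated. There are $\sO_X$-linear surjections
\[
(f'_*\sO_{Y'})^\vee\otimes\fg\to\sT_1,\qquad
\sT_1\otimes\sT_i\to\sT_{i+1}/\sT_i.
\]
On $\bP^1$, global generation passes to quotients, tensor products and
extensions. Hence all $u^*\sT_i$ are globally generated, and so is $u^*T_X$
by Lemma \ref{lem:adm}.

Among the rational curves which meet $B$ without being contained in it,
choose one of least degree for some ample divisor. It is free, so it belongs
to a covering family $\sK$. Consider a limit of members of $\sK$ through a
point $x\notin B$. If this cycle is not integral, then each of its
components is contained in $B$ or disjoint from $B$. Being connected, the
cycle is then disjoint from $B$, which is absurd. So $\sK$ is a family of
minimal rational curves.

Let $x$ be general, and let $C$ be a general member of a component of
$\sK_x$. It meets $B$ transversally at general points, so some component of
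$f'^{-1}(C)$ has two distinct points $y,y'$ over $x$. Each $\xi\in\fg$ is a
section of $f'^*T_X$. Its image in the trivial quotient given by (a) is
constant along that component. Hence $\xi(y)-\xi(y')$ lies in the affine
tangent space of $\sC_x$ at the tangent direction of $C$. By the definition
of $Y'$, this vector is non-zero for some $\xi$. There are only finitely
many pairs $(y,y')$, so one non-zero vector lies in all tangent spaces of a
component of $\sC_x$. That component is a cone, and (b) applies.
\end{proof}

\begin{lemma}\label{lem:bundle}
There are an open subset $X^\circ\subset X$ with complement of codimension
at least $2$, and an \'etale locally trivial $\bP^d$-bundle
$\pi:X^\circ\to Z^\circ$, $d\geq1$, whose fibers meet $B$.
\end{lemma}

\begin{proof}
Let $q:U\to X$ be as in (c). Both $K_U$ and $q^*K_X$ have degree $-d-1$ on
lines. So we may assume that $q$ is \'etale, after shrinking the base. The
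fibers of $U$ define a multivalued foliation on $X$, that is, a subvariety
of the Grassmann bundle of $T_X$. Let $\tilde X$ be the normalization of $X$
in its function field. Then $\tilde X$ carries a foliation whose general
leaves are compact and avoid the ramification locus of $\tilde X\to X$.

We claim that $\tilde X=X$. Each $\xi\in\fg$ lifts to $Y\times_XU$, and the
lift descends to the Stein factorization of the proper map to the base of
$U$. So the pull-back of the multivalued foliation to $Y$ is $G$-invariant.
On an open orbit, it is therefore given locally by regular foliations which
are pairwise distinct at every point.

Suppose that $\tilde X\to X$ is ramified along a prime divisor
$\tilde\Delta$, with image $\Delta$. By Lemma \ref{lem:adm}, some component
$\Delta'$ of $f^{-1}(\Delta)$ meets an open orbit. On a polydisc $\Omega$
around a general point of $\Delta'$, the map $f$ is the quotient by a
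reflection $\iota$ of finite order (possibly trivial) which fixes $\Delta'$.
The foliations on $\Omega$ correspond to the lifts $\Omega\to\tilde X$ of
$f$. Choose a lift which sends $\Delta'$ to $\tilde\Delta$. Since general
leaves avoid $\tilde\Delta$, the corresponding foliation is tangent to
$\Delta'$. It thus agrees with its $\iota$-translate along $\Delta'$, so it
is $\iota$-invariant. Hence the lift descends to a local section of
$\tilde X\to X$ through $\tilde\Delta$, a contradiction. As $X$ is simply
connected, the claim follows.

So $X$ has a foliation whose general leaves are embedded copies of $\bP^d$
with trivial normal bundle. Let $X^\circ$ be the union of all such leaves.
It is a $\bP^d$-bundle over an open subset $Z^\circ$ of the Hilbert scheme.

Put $F:=\C(Z^\circ)$. Let $F_j$ be the algebraic closure of $F$ in $L_j$; it
is $G$-stable. Let $X_j$ be the normalization of $X$ in $KF_j$, and
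$X_j^\circ$ the preimage of $X^\circ$, which is again a $\bP^d$-bundle.
Composing $\xi\in\fg$ with the trace of $Y_j\to X_j$, we obtain a vector
field $\theta_\xi$ on $X_j$. It coincides with $\xi$ on $F_j$, and is
logarithmic along the extensions of invariant valuations. Thus the connected
group $A_j\subset\Aut(X_j)$ generated by the flows of the $\theta_\xi$
preserves $F_j$ and fixes those valuations.

Suppose that a prime divisor $\Delta$ is disjoint from $X^\circ$. Choose a
component $\Delta'\subset Y_j$ of its preimage which is not $G$-stable, and
let $\Delta_j\subset X_j$ be its image. Since $\Delta$ misses the general
fibers, some non-zero $h\in F_j$ vanishes on $\Delta_j$. If $\Delta_j$ were
$A_j$-stable, we would have $\ord_{\Delta'}(\xi h)\geq\ord_{\Delta'}(h)$ for
all $\xi$, so that $\Delta'$ would be $G$-stable. Hence $\Delta_j$ meets an
$A_j$-translate of $X_j^\circ$.

Take a normal model of $F$ on which the restriction of $\ord_\Delta$ is a
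divisor, and normalize it in $F_j$. Near a general point of the image of
$\Delta_j$, this cover is a quotient of polydiscs $\Omega'\to\Omega$ by a
reflection $\iota$. We have just seen that $X_j$ contains a $\bP^d$-bundle
$\sP\to\Omega'$ as an open subset. Away from the mirror of $\iota$, it is
the pull-back of $X^\circ$. As $\sP$ is the normalization of its image in
$X\times\Omega'$, the action of $\iota$ extends to $\sP$. The map
$\sP/\iota\to X$ is quasi-finite and injective off a divisor, hence an open
immersion. So $\sP/\iota$ is smooth. Since $\iota$ has a fixed point in
each fiber over the mirror, Chevalley's theorem forces it to act trivially
on these fibers. Thus $\sP/\iota\to\Omega$ is a $\bP^d$-bundle, and $\Delta$
meets $X^\circ$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:split}
The bundle $\pi$ extends to a product decomposition $X\cong\bP^d\times X''$,
and no invariant valuation is trivial on $F=\C(X'')$.
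\end{lemma}

\begin{proof}
We keep the notation of the previous proof. The variety $Z^\circ$ is simply
connected and has only constant regular functions. This remains true when we
remove closed subsets of codimension at least $2$, as we shall do freely.

Let $k:=\bar F$ and let $\bP E$ be the geometric generic fiber of $\pi$. Let
$\sD$ be the set of multifields $D$ on $E$ with the following two
properties. First, the coefficients of the family of conjugates of $D$ over
$K$ are regular on $Z^\circ$, as sections of the bundles associated with the
$\PGL(E)$-modules $\End(\Sym^iE^*)$. Second, the derivation $K\to\bar K$
induced by $D$ is logarithmic along all invariant valuations. Both
properties can be checked on $X_j$, so $\sD$ is preserved by each $A_j$.

Linearizing the pull-back of $\omega_{X^\circ/Z^\circ}$, we let $\xi$ and
its trace $\theta_\xi$ act on this line bundle. Then
$D_\xi:=\xi-\theta_\xi$ becomes an element of $\sD$ (one for each $j$ and
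each embedding $L_j\to\bar K$), with trace zero over $k(E)$. Since $B$ meets
the fibers of $\pi$, some $D_\xi$ is non-zero. So $N:=N(\sD)$ differs from
$E^*$.

The subspace $\bP(N^\perp)\subset\bP E$ is defined over $F$. Its closure in
$X_j$ is $A_j$-stable, and all $D_\xi$ vanish on $N$. Since
$\xi=\theta_\xi+D_\xi$, it follows that $\sT_1$ is tangent to its closure in
$X$. By Lemma \ref{lem:adm}, we get $N=0$.

Let $W_1,\ldots,W_s$ be as in Lemma \ref{lem:aut}, and $W$ their sum. Then
$\bP W^*$ spreads out to a projective bundle over $Z^\circ$. Take a large
finite subset of $\sD$, stable under conjugation over $K$, and restrict it
to $W$. Its coefficients form a section $p$ of an associated vector bundle.
Every invariant polynomial in $p$ is a regular function on $Z^\circ$, hence
a constant. By Lemma \ref{lem:aut}(ii), the generic value of $p$ has closed
orbit. So all values of $p$ lie in one closed orbit. This reduces the
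structure group to the stabilizer, and then to its neutral component, as
$Z^\circ$ is simply connected. Therefore $W_1$ is defined over $F$, and the
bundle $\bP W_1^*$ is trivial.

The linear projection $\bP E\dasharrow\bP W_1^*$ thus gives a rational map
$x=[x_0:\cdots:x_m]:X\dasharrow\bP^m$, where $m\geq1$ and the $x_i$ are
sections of a line bundle $M$. Their common zero locus $C$ has codimension
at least $2$, and $x$ is smooth and surjective on
$X^\bullet:=X^\circ\setminus C$. For $D\in\sD$, the elements $D(x_i)$ are
integral over $\sO(Z^\circ)[x]=\C[x]$. We show that $C$ is empty.

Let $S$ be a finite normal graded extension of $\C[x]$ which contains the
$D(x_i)$, and let $\varphi:S\to\C[x]$ be as in Lemma \ref{lem:laz}. View $D$
as a derivation of $\bigoplus_{n\in\Z}M^n$ with values on a finite cover of
$X^\bullet\times_{\bP^m}\Proj S$. Take its trace to this fiber product,
which is normal, and then apply $\varphi$. We obtain a derivation $\delta$
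of degree $-1$ of $\bigoplus M^n$ on $X^\bullet$, with
$\delta(x_i)=\varphi(Dx_i)\in\C$. It extends to $X$. As $N=0$, the vectors
$(\delta(x_i))_i$ obtained in this way span $\C^{m+1}$. So the differentials
of the $x_i$ are independent along $C$. Hence $C$ is smooth, with ideal
generated by the $x_i$.

Next, linearize $f^*M$. The connected group $A_j$ preserves $W_1$, so
$\theta_\xi(x_i)$ is a combination of $x_0,\ldots,x_m$ with coefficients in
$F_j$. These coefficients are regular on $X_j^\circ$, hence constant. So
$\xi(x_i)$ is algebraic over $\C[x]$, and the sections of $f^*M$ on $Y_j$
which are algebraic over $\C[x]$ form a $G$-module. These sections are
integral over $\C[x]$, since $X^\bullet\to\bP^m$ is smooth and surjective.
Thus the integral closure of $I_C\sO_Y$ is $G$-stable. Every component of
$C$ would be admissible, so $C=\emptyset$.

It follows that $W_1=E^*$, that $X^\circ\cong\bP^d\times Z^\circ$, and that
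$x$ is a morphism. The vector fields of $\bP^d$ extend to $X$, so
$\PGL_{d+1}$ acts on $X$, and $x$ is equivariant. The stabilizer of a point
of $\bP^d$ acts trivially on the fiber $X''$ at that point. Hence
$X\cong\bP^d\times X''$. The last assertion follows from
Lemma \ref{lem:noval}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:product}]
Suppose that $B=\emptyset$. Then $Y_j'=X$ for all $j$, as $X$ is simply
connected. Let $M$ be a line bundle with linearized pull-back, and $\rho_j$
the trace of $Y_j\to X$. The function $(\xi s-\rho_j\xi s)/s$ on $Y_j$ is
independent of the non-zero rational section $s$ of $M$. So it is constant,
and it vanishes since its trace does. Thus $H^0(X,M)$ is a $G$-submodule of
$H^0(Y_j,f^*M)$. Applying this to ample line bundles, we see that the action
on $Y_j^\sharp$ descends to $X^\sharp$, with vector fields $\rho_j\circ\xi$.
This gives (i) and (iii). The center of an invariant valuation would be
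stable under all these actions, contrary to Lemma \ref{lem:adm}. This gives
(ii).

If $B\neq\emptyset$, write $X=\bP E\times X''$, where $E$ is now a complex
vector space. The Stein factorization $Y''$ of $Y\to X''$ is a spherical
cover of $X''$ with no admissible submanifold, and we argue by induction on
the dimension. Assertion (i) is then clear. An invariant valuation of $X$
has non-trivial restriction to $\C(X'')$ by Lemma \ref{lem:split}. Since
$\C(X'')$ is algebraically closed in $K$, every extension of this
restriction to $Y''$ comes from an extension to $Y$ of the given valuation.
So the restriction is invariant, and (ii) follows.

For (iii), write $X^\sharp=((E\setminus0)\times X''^\sharp)/\bG_m$, where
$\bG_m$ acts on the $T$-bundle $X''^\sharp$ through a cocharacter $\chi$ of
$T$. After linearizing $f^*\sO(1)$, we may compute on
$(E\setminus0)\times X''^\sharp$. On each $Y_j$ we have $\xi=\xi_E+\xi''$,
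where $\xi_E$ is a multifield on $E$, and $\xi''$ comes from the action of
$G$ on $Y''^\sharp$. Let $N\subset E^*$ be the subspace on which all $\xi_E$
are linear. As $B$ meets the fibers $\bP E$, we have $N\neq E^*$.

Let $S:=\bigoplus_nH^0(Y_j,f^*\sO(n))$, let $\varphi:S\to\C[E]$ be linear of
degree $-1$, and let $\ell\in E^*$. The trace of $Y_j\to\Proj S\times X''$
followed by $\ell\varphi$ is a section of $(f_*\sO_Y)^\vee$. Since
$\varphi(1)=0$, it sends $\xi$ to $\ell\partial_a$, where
$a:=\varphi\circ\xi_E\in E$. By Lemma \ref{lem:laz}, the subspace
$E':=\{a\mid E^*\partial_a\subset\fh\}$ therefore contains $N^\perp\neq0$.
Taking brackets with the $\rho_j\circ\xi$, we see that $E'^\perp$ is stable
under all $\rho_j\circ\xi_E$. Being contained in $N$, it is stable under all
$\xi_E$. If $E'\neq E$, then $\bP E'\times X''$ is admissible. Hence
$\fgl(E)\subset\fh$.

Using the linear forms on $f_*\sO_Y$ which factor through the trace to
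$\bP E\times Y''$, we now see that $\fh$ contains the corresponding algebra
for $X''^\sharp$. The field defined by $\chi$ has the same image on
$X^\sharp$ as an element of $\fgl(E)$. Finally, $Y_1''^\sharp$ is spherical
under $G\times\bG_m$, with $\bG_m$ acting by $\chi$. The induction
hypothesis for this group yields a group $G_0''$, and
$G_0:=\GL(E)\times G_0''$ has the required properties.
\end{proof}

\section{A degeneration of the Cox ring}\label{sec:deg}

Now let $f:Y\to X$ be any spherical cover with $Y$ irreducible, and put
$L:=\C(Y)$. The group $\Pic X$ is a lattice. Let $\hat X\to X$ be the
universal torsor, under the torus $T_0$ dual to $\Pic X$, and set
\[
R:=\bigoplus_{M\in\Pic X}H^0(X,M),\qquad
S:=\bigoplus_{M\in\Pic X}H^0(Y,f^*M).
\]
The Cox ring $R$ is factorial \cite[Sec.~1.4]{ADHL}. We replace $G$ by
$G\times T_0$. Then $Y\times_X\hat X$ is spherical, so $S$ is normal and
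finitely generated. Since $S$ is integral over $R$, the latter is finitely
generated too, and $S$ is finite over it. The open orbit of $\Spec S$ is
mapped into the smooth open subset $\hat X$ of $\Spec R$.

Put $X_0:=X$. As long as $X_i$ has an admissible submanifold, blow it up and
let $X_{i+1}$ be the exceptional divisor, with the spherical cover of
Lemma \ref{lem:adm}. We end with a manifold $Z:=X_r$ without admissible
submanifold, and a spherical cover $g:\bigsqcup_{j\in J}Z_j\to Z$. Starting
from $X_0^\sharp:=\hat X$, let $X_{i+1}^\sharp$ be the fiber product of the
pull-back of $X_i^\sharp$ with the punctured normal bundle of $X_{i+1}$.
This gives a principal bundle $Z^\sharp\to Z$ under $T:=T_0\times\bG_m^r$,
whose pull-backs $Z_j^\sharp$ are $G$-linearized.

A valuation of $K$ defines a filtration of $R$, by the order of vanishing of
sections. Similarly, a valuation of $L$ defines a filtration of $S$. If
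$r=0$, the valuation in the next lemma is the trivial one.

\begin{lemma}\label{lem:val}
There is an invariant valuation $v$ of $K$ whose extensions $w_j$ to $L$ are
indexed by $J$, with the following properties. The fraction field of
$\gr_vR$ is $\C(Z^\sharp)$. That of $\gr_{w_j}S$ is, $G$-equivariantly, the
function field of a bundle over $Z_j$ which lifts $Z_j^\sharp$ along an
isogeny of tori $T_j\to T$.
\end{lemma}

\begin{proof}
The successive orders of vanishing along $X_1,\ldots,X_r$ define a valuation
$\nu$ of $K$ with values in the lexicographically ordered group $\Z^r$, and
residue field $\C(Z)$. Its extensions $\nu_j$ to $L$ are indexed by $J$, are
$G$-invariant, and have residue fields $\C(Z_j)$.

Blowing up the same submanifolds in the ambient spaces, we realize $Z$ as a
transversal intersection of $r$ divisors in a smooth model $X^+$ of $X$.
Then $\nu$ is monomial in their local equations $t_1,\ldots,t_r$. Likewise,
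$\nu_j$ is monomial along an orbit of codimension $r$ in a smooth toroidal
model $Y^+$ of $Y$. After further blow-ups of orbit closures, the map
$Y^+\dasharrow X^+$ is defined at the generic point of this orbit, and each
$t_i$ is there a unit times a monomial in the boundary equations. The matrix
of exponents is invertible.

Let $v$ be the monomial valuation with integer weights
$a_1\gg\cdots\gg a_r>0$ on the $t_i$. It then has a monomial, hence
$G$-invariant, extension $w_j$ along each of these orbits. The $w_j$ are
distinct, and have the same local degrees as the $\nu_j$. These degrees add
up to $[L:K]$, so $v$ has no other extension. Finally, the fraction field of
the graded ring of a monomial valuation is the function field of the normal
bundle of the stratum, whatever the weights. This gives the remaining
assertions.
\end{proof}

Rescale $v$ so that all $w_j$ take integer values. Consider the Rees
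algebras
\[
\sR:=\bigoplus_{m\in\Z}\{v\geq m\}\,t^{-m}\subset R[t^{\pm1}],\qquad
\sS:=\bigoplus_{m\in\Z}\{\min_jw_j\geq m\}\,t^{-m}\subset S[t^{\pm1}].
\]
They are normal, and $\sS$ is integral over $\sR$. We still denote by
$f:\sY\to\sX$ the map of their spectra, and by $\sY_0\to\sX_0$ its fiber at
$t=0$. The scheme $\sY_0$ is reduced, and $\sX_0=\Spec\gr_vR$ is integral.

We recall the structure of $\sY$, see \cite{AB,P,T}. We have
$S=\bigoplus S_\lambda$, where the simple modules $S_\lambda$ are indexed by
the lattice points of a rational polyhedral cone $\Sigma$. Each $w_j$ is
given by a linear form on $\Sigma$, and $\sS$ is the sum of the
$S_\lambda t^{-m}$ with $m\leq\min_jw_j(\lambda)$. So $\sY$ is an affine
spherical $G\times\bG_m$-variety. The domains of linearity of $\min_jw_j$
subdivide $\Sigma$ into cones $\Sigma_j$, $j\in J$, which we call
\emph{tiles}. They correspond to the components $V_j$ of $\sY_0$. These are
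spherical $G$-varieties, with the fraction fields described in
Lemma \ref{lem:val}. In particular, each $Z_j^\sharp$ is spherical. Two
components meet in codimension one exactly when their tiles have a common
facet. We then call their intersection a \emph{fold}.

Consider a face of the subdivision which has codimension $c$ and meets the
interior of $\Sigma$. A highest weight vector whose weight is interior to
this face vanishes on all colors. By the local structure theorem, near a
general point of the corresponding subvariety, $\sY$ is the product of a
smooth germ and a toric germ of dimension $c+1$. Here $t$ is a monomial with
a simple zero on each toric divisor, and the complement of $\sY_0$ lies in
the open orbit.

As $\sS$ is Cohen--Macaulay and finitely generated, so is its direct summand
$\sR$. Moreover, $\sR$ is factorial, since $t$ is prime and $\sR[t^{-1}]$ is
factorial. So $\sR$ is \emph{Gorenstein}. We have
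\begin{equation}\label{eqn:ram}
f^*(K_\sX+\sX_0)=K_\sY+\sY_0-\mathrm{Ram},\qquad \mathrm{Ram}\geq0.
\end{equation}
By \cite[Prop.~5.20]{KM}, the pair $(\sX,\sX_0)$ is log canonical at $f(y)$
whenever $(\sY,\sY_0)$ is log canonical at $y$. In particular, $\sX_0$ has
at worst nodes in codimension one. Let $V$ be its normalization. A prime
divisor of $V$ is \emph{double} if it lies over the locus of nodes.

\begin{lemma}\label{lem:special}
{\rm (i)} We have $\sO(V)=\bigoplus_\mu H^0(Z,M_\mu)$, where $\mu$ runs over
the characters of $T$ in some rational cone, and $M_\mu$ is the line bundle
associated with $Z^\sharp$ and $\mu$.

{\rm (ii)} If $\Delta\subset V$ is double, then each $V_j$ contains exactly
one prime divisor over $\Delta$, and this divisor is a fold.
\end{lemma}

\begin{proof}
(i) The torus $T_j$ acts on $\C(V_j)$ and commutes with $G$. So it acts by
scalars on each simple submodule of $\sO(V_j)$, and it preserves $\sO(V_j)$
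and all its $G$-stable ideals. Hence
$A:=\sO(V)=\sO(V_j)\cap\C(Z^\sharp)$ is a sum of weight spaces $A_\mu$, each
a finite-dimensional space of rational sections of $M_\mu$.

Fix $\mu$ in the weight cone of $A$, and choose $m>0$ such that
$\bigoplus_nA_{nm\mu}$ is generated by $A_{m\mu}\neq0$. Let $I$ be the
fractional ideal on $Z$ generated by $A_{m\mu}$. Its pull-back to $Z_j$ has
the same integral closure as the $G$-stable fractional ideal generated by
$\sO(V_j)_{m\mu}$. So on the normalized blow-up of $I$, each component of
the divisor of $I$ is an invariant valuation of $Z$. By
Proposition \ref{prop:product}(ii), we get $I=\sO_Z$. Thus
$\bigoplus_nH^0(Z,M_{n\mu})$ contains $\bigoplus_nA_{n\mu}$ and is integral
over it. They are equal, as $A$ is normal.

(ii) The map $f$ is open, so each germ of $\sY_0$ maps onto the
corresponding germ of $\sX_0$. Hence all divisors over $\Delta$ are folds.
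They are stable under $G$ and $T_j$. The restriction of $\ord_\Delta$ to
$\C(Z)$ is then trivial, as it would otherwise be an invariant valuation. So
$\ord_\Delta$ is defined by a cocharacter of $T$. Each of its extensions to
$\C(V_j)$ is defined by the corresponding rational cocharacter of $T_j$,
which gives uniqueness.
\end{proof}

To rule out double divisors, we need to understand codimension two.

\begin{lemma}\label{lem:local}
Consider a face of codimension $2$ which meets the interior of $\Sigma$. Let
$y$ be a general point of the corresponding subvariety, and $x:=f(y)$. Then
a transversal surface section of $\sX_0$ at $x$ is normal, or a normal
crossing of two branches, or a degenerate cusp. In the last case, $f$ maps
the cycle of branches of $\sY_0$ at $y$ isomorphically onto the cycle of
branches of $\sX_0$ at $x$.
\end{lemma}

\begin{proof}
Cutting by general functions on $\sX$, we may assume that $(\sY,y)$ is a
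toric germ of dimension three and $(\sX,x)$ a normal Gorenstein germ. The
fibers $\sX_t$, $t\neq0$, are smooth, because before cutting they lie in the
image of the open orbit. Let $\Phi$ be the Milnor fiber of $(\sX,x)$. The
Milnor fiber $f^{-1}(\Phi)$ of $(\sY,y)$ is homotopy equivalent to any orbit
of the compact $2$-torus in it.

By \eqref{eqn:ram}, the Gorenstein surface germ $\sX_0$ is semi-log
canonical. If it is not normal, then it is a normal crossing, a pinch point
or a degenerate cusp \cite[Thm.~4.21]{KSB}.

Suppose that it is a pinch point. Then $\sX$ has equation $a^2=h(b,c,t)$,
with $h(b,c,0)=b^2c$. So $\Phi$ is the double cover of a ball, branched
along the smooth curve $C:=\{h(\cdot,\cdot,t)=0\}$. The boundary of $C$
consists of a circle near $c=0$ and of two strands near $b=0$, which form
one or two circles. The first circle links the others positively, so it does
not bound a component of $C$ by itself. It follows that $\chi(C)\leq1$, with
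equality only if one strand bounds a disc component $C_1$ of $C$. Thus
$\chi(\Phi)=2-\chi(C)\geq1$.

Let $\Psi\subset\Phi$ be the part near a compact annulus in the double curve
$a=b=0$. Up to homotopy, $\Psi$ is a bundle of annuli over a circle, whose
monodromy exchanges the two ends; that is, $\Psi$ is a Klein bottle. The
double curve is the image of a fold, so we may assume that $f^{-1}(\Psi)$
contains an orbit of the compact torus. For every local system $\sL$ of
complex vector spaces on $\Phi$, pull-back by $f$ is injective on
cohomology. Hence so is the restriction
\[
H^*(\Phi,\sL)\to H^*(\Psi,\sL).
\]
Taking $\sL=\C$, we get $\chi(\Phi)\leq1$. So $\chi(\Phi)=1$, and the disc
$C_1$ exists. An equation of $C_1$ vanishes to even order on $\Phi$, and its
square root defines a local system $\sL$ of rank one. It has monodromy $-1$
on the fibers of $\Psi$, so $H^*(\Psi,\sL)=0$. Then $\chi(\Phi)=0$, a
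contradiction.

Suppose now that $\sX_0$ is a degenerate cusp. Its normalized branches form
a cycle, each with two conductor curves. These curves pull back to folds, so
the cycle of $\sY_0$ is a covering of that of $\sX_0$. Also, $x$ is a log
canonical center of $(\sX,\sX_0)$, so \eqref{eqn:ram} gives
$\mathrm{Ram}=0$. The Galois closure $\sY'$ of $\sY\to\sX$ is then \'etale
in codimension one over $\sY$, hence a toric germ with the same cycle. Its
Galois group acts freely on the Milnor fiber $\Phi'$ of $\sY'$, by purity of
the branch locus.

If the covering of cycles has degree at least $2$, then some element
$\gamma$ of this group shifts the cycle non-trivially. Now $\gamma$ acts on
the lattice of monomials modulo units, fixing $t$ and permuting the toric
divisors by this shift. The quotient of this lattice by $t$ is
$H^1(\Phi',\Z)$, on which $\gamma$ is therefore a non-trivial rotation. So
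its Lefschetz number $\det(1-\gamma)$ is non-zero, and $\gamma$ has a fixed
point in $\Phi'$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:normal}
The ring $\gr_vR$ is normal.
\end{proposition}

\begin{proof}
Since $\sX_0$ is Cohen--Macaulay, it suffices to show that there is no
double divisor. Each double divisor $\Delta$ is glued in $\sX_0$ to a double
divisor $\Delta'$, possibly equal to $\Delta$. For $j\in J$, let
$\tau_\Delta(j)$ be the index of the other component through the fold of
$V_j$ over $\Delta$. In that component the fold lies over $\Delta'$. So
$\tau_\Delta$ is a permutation of $J$ without fixed point, with inverse
$\tau_{\Delta'}$.

We attach a permutation of $J$ to each passage from a tile $\Sigma_j$ to an
adjacent one. It is $\tau_\Delta$ if the fold, viewed in $V_j$, lies over a
double divisor $\Delta$, and the identity otherwise. We claim that the
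product of these permutations around an interior face of codimension $2$ is
trivial. Let $x$ be as in Lemma \ref{lem:local}. The claim is clear if
$\sX_0$ is normal at $x$. For a normal crossing, the product is a power of
$\tau_{\Delta'}\tau_\Delta=1$.

For a degenerate cusp, the product is the permutation $\omega$ obtained by
going once around the cycle of $\sX_0$, starting from some point $x_1\in V$
over $x$. Let $j\in J$ be arbitrary, and choose $y'\in V_j$ over $x_1$.
Folds are normal, so double divisors are unibranch by
Lemma \ref{lem:special}(ii). Thus every point of $V$ over $x$ lies on two
distinct double divisors, and every component of $\sY_0$ through $y'$ has
two distinct folds through $y'$. Hence $y'$ is a general point for a face of
codimension $2$ which is surrounded by tiles, that is, an interior face. By
Lemma \ref{lem:local} applied at $y'$, going once around the cycle of
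$\sX_0$ leads back to $V_j$. So $\omega(j)=j$, and the claim is proved.

The interior of $\Sigma$ is simply connected. By the claim, there are
permutations $\gamma_j$ of $J$ such that
$\gamma_{\tau_\Delta(j)}=\tau_\Delta\gamma_j$ for all double $\Delta$, and
$\gamma_{j'}=\gamma_j$ across all other folds.

Consider $\sW:=\sY\times_\sX\sY$. All its components dominate $\sX$, and
they correspond to those of $Y\times_XY$. As $X$ is smooth and simply
connected, the monodromy group of $Y\to X$ is generated by inertia elements
of divisors. For such an element $\sigma$, the components given by the pairs
of sheets $(y,y')$ and $(y,\sigma y')$ coincide or meet in codimension one.
So $Y\times_XY$ is connected in codimension one, and so is $\sW$. A suitable
combination of the gradings by $\Pic X$ and by $t$ is a positive grading of
$\sW$. Grothendieck's connectedness theorem \cite[XIII.2.1]{SGA2}, applied
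at the vertex, shows that the hypersurface
$\sW_0=\sY_0\times_{\sX_0}\sY_0$ is connected in codimension one as well.

Each component of $\sW_0$ maps onto a pair of components $V_j,V_{j'}$, and
all pairs occur. Assign to it the permutation $\gamma_j^{-1}\gamma_{j'}$.
Suppose that two components meet along a divisor, and choose a local branch
of each at a general point of it. If these lie over the same branch of
$\sX_0$, then $\gamma_j$ and $\gamma_{j'}$ are the same for both components.
Otherwise, $\gamma_j$ and $\gamma_{j'}$ are both multiplied on the left by
the same $\tau_\Delta$. So $\gamma_j^{-1}\gamma_{j'}$ is the same for all
components, and it is trivial on the diagonal. Thus all $\gamma_j$ are
equal. A double divisor $\Delta$ would then satisfy $\tau_\Delta=1$, which
is impossible.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

By Blanchard's lemma, $G$ acts on the Stein factorization of $f$. So we may
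assume that $f$ is finite, and use the notation of Section \ref{sec:deg}.
If $Y$ is a flag variety, then $X$ has no admissible submanifold, and (iii)
is Proposition \ref{prop:product}(i).

In general, Lemma \ref{lem:special} and Proposition \ref{prop:normal} give
\[
R_0:=\sR/t\sR=\bigoplus_\mu H^0(Z,M_\mu),
\]
the sum being over the lattice points of a cone. Let $\varphi$ be an
$\sO_Z$-linear form on $\bigoplus_jg_*\sO_{Z_j}$. Given an element of
$\sS/t\sS$, restrict it to each $V_j$ and take the trace to
$\C(Z_j^\sharp)$. The result is integral over $R_0$, so it lies in
$\bigoplus_\mu H^0(Z_j,g^*M_\mu)$, with $\mu$ in the same cone. Applying
$\varphi$, we obtain an $R_0$-linear map $\varphi_0:\sS/t\sS\to R_0$ of
degree zero.

The $\sR$-module $\sS$ is maximal Cohen--Macaulay and $\sR$ is Gorenstein,
so $\Ext^1_\sR(\sS,\sR)=0$. Hence $\varphi_0$ lifts to an $\sR$-linear map
$\tilde\varphi:\sS\to\sR$, of degree zero for the grading by
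$\Pic X\times\Z$. For $\xi\in\fg$, the composition $\tilde\varphi\circ\xi$
is a $\C[t]$-linear derivation of $\sR$ of degree zero. It induces on $R_0$
the vector field $\varphi\circ\xi$ of $Z^\sharp$.

Let $H$ be the linear algebraic group of graded $\C[t]$-automorphisms of
$\sR$. We have shown that the image of its Lie algebra in the derivations of
$R_0$ contains the algebra $\fh$ attached to $Z^\sharp$ in
Section \ref{sec:curves}. The group $G_0$ of
Proposition \ref{prop:product}(iii) acts on $R_0$, and its image therefore
lies in that of $H$. By the Levi decomposition, some connected reductive
subgroup $G'\subset H$ maps isogenously onto the image of $G_0$.

The group $G'$ acts on the graded ring $R=\sR/(t-1)\sR$, hence on $X$. It
preserves the filtration by $v$, so $R\cong R_0$ as $G'$-modules. As
$Z^\sharp$ is spherical under $G_0$, the module $R_0$ is multiplicity-free.
So is $\bigoplus_nH^0(X,M^n)$ for $M$ ample, and thus $X$ is spherical under
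$G'$. This proves (i). If $G$ is a torus, then $R_0$ is multiplicity-free
under a maximal torus of $G'$, and (ii) follows in the same way. \qed

\section{An application}\label{sec:appl}

An image of a spherical variety is a priori only unirational, and has no
evident automorphisms. Theorem \ref{thm:main} and the basic properties of
spherical varieties yield:

\begin{corollary}
Let $X$ be a projective manifold which is the image of a complete spherical
variety, for instance of a wonderful compactification. Then $X$ is rational,
and $\Aut(X)$ has only finitely many orbits in $X$.
\end{corollary}

This applies in particular to every smooth quotient of a projective
spherical variety by a finite group of automorphisms, whether or not the
group normalizes $G$.

\begin{remark}
The smoothness of $X$ cannot be dropped. The non-abelian group $\Gamma$ of
order $21$ has an irreducible representation of dimension $3$, and acts on
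$\bP^2$ freely in codimension one. Vector fields on $\bP^2/\Gamma$ lift to
invariant vector fields on $\bP^2$, which vanish by Schur's lemma. So
$\bP^2/\Gamma$ is not spherical. In view of \cite[Thm.~1.7]{Liu}, one may
ask whether every normal image of a complete spherical variety is a finite
quotient of a spherical variety. Our argument does not answer this question,
since it uses smoothness both in Section \ref{sec:curves} and in
Lemma \ref{lem:local}.
\end{remark}

\end{document}
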